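\documentclass[10pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\sg}{\mathrm s}
\newcommand{\m}{\mathsf m}
\newcommand{\one}{\mathbf 1}

\title{The Eyring--Kramers law for tunneling\\ of the planar Ising model at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Metropolis and heat-bath dynamics of the Ising model without external field on a large two-dimensional torus, at any fixed temperature below the critical one. We determine the spectral gap and the mean tunneling time between the two phases up to a factor $1+o(1)$. On the $K\times K$ torus the mean tunneling time is asymptotic to $\pi K^2e^{2\alpha K}/(2D\sinh\alpha)$, where $\alpha$ is Onsager's surface tension and $D$ is the mobility of a flat interface. The existence and positivity of $D$ are part of the result. We also prove that the rescaled tunneling time is asymptotically exponential, and we find the mixing time up to constant factors.
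\end{abstract}

\section{Introduction and main results}

\subsection{Model description}
The Ising model on the periodic $K\times L$ grid has vertex set $\Lambda=\Z_K\times\Z_L$, made of $L$ rows of $K$ sites, and configuration space $\cX=\{-1,+1\}^\Lambda$. Its Hamiltonian and Gibbs measure are
\[
H(\s)=-\sum_{x\sim y}\s_x\s_y,\qquad \mu(\s)\propto e^{-\beta H(\s)},
\]
where the sum runs over nearest-neighbor edges. The inverse temperature $\beta>\beta_c=\frac12\log(1+\sqrt2)$ is fixed throughout.

Let $\s^x$ be $\s$ with the spin at $x$ flipped. The dynamics $(X_t)_{t\ge0}$ runs in continuous time and jumps from $\s$ to $\s^x$ at rate
\[
c_x(\s)=\varphi\big(\beta H(\s^x)-\beta H(\s)\big),
\]
where $\varphi$ is positive and nonincreasing, with $\varphi(u)=e^{-u}\varphi(-u)$. The Metropolis dynamics has $\varphi(u)=\min\{1,e^{-u}\}$ and the heat-bath dynamics has $\varphi(u)=1/(1+e^u)$. The process is reversible for $\mu$. We write $\cL$ for its generator, $P_t$ for its semigroup and $\cE(f,g)=-\mu(f\cL g)$ for its Dirichlet form, with $\cE(f)=\cE(f,f)$. The process started from $\s$ is $X^\s$, and $X^+,X^-$ start from the two constant configurations.

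\subsection{Main results}
At fixed temperature the all-plus configuration has probability exponentially small in the volume, so the target of tunneling has to be a phase. Define clusters of equal spins using the edges of $\Lambda$ together with the diagonals $\{x,x+(1,1)\}$. A \emph{cross} is a cluster containing two cycles that wind around the torus in independent directions. Let $\cX^+$ and $\cX^-$ be the disjoint sets of configurations with a plus cross and with a minus cross. Each has probability tending to $1/2$. The \emph{tunneling time} is
\[
\tau=\inf\{t\ge0: X^-_t\in\cX^+\}.
\]
Let $\lambda$ be the spectral gap of $-\cL$. Let $t^{\rm mix}(\e)$ be the first time at which the law of $X_t^\s$ is within total variation distance $\e$ of $\mu$ for all $\s$. Finally, let
\[
\alpha=2\beta+\log\tanh\beta>0
\]
be the surface tension of an interface parallel to an axis.

\begin{thm}[Eyring--Kramers law at fixed temperature]\label{thm:main}
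For every $\beta>\beta_c$ there is a constant $D\in(0,\infty)$, depending only on $\beta$ and $\varphi$, with the following property. Fix $R\ge1$ and let $K\to\infty$ with $K\le L\le RK$. Then:
\begin{itemize}
\item[\rm(i)] $\displaystyle\lambda=(1+o(1))\,\frac{2D\sinh\alpha}{\pi}\Big(\frac{e^{-2\alpha K}}{K^2}+\frac{e^{-2\alpha L}}{L^2}\Big)$;
\item[\rm(ii)] $\E\tau=(2+o(1))/\lambda$;
\item[\rm(iii)] $\tau/\E\tau$ converges in distribution to $\mathrm{Exp}(1)$;
\item[\rm(iv)] $\log\frac1{2\e}-o(1)\le\lambda\,t^{\rm mix}(\e)\le\log\frac1\e+o(1)$ for every $\e\in(0,\frac12)$.
\end{itemize}
\end{thm}

\begin{cor}[Square and rectangular grids]
In the same limit,
\[
\frac{\E\tau}{K^2e^{2\alpha K}}\longrightarrow
\begin{cases}\pi/(2D\sinh\alpha)&\text{if }L=K,\\ \pi/(D\sinh\alpha)&\text{if }L-K\to\infty.\end{cases}
\]
\end{cor}

The constant $D$ is the \emph{mobility}: an interface winding once around the rows moves like a Brownian motion with generator $(D/K)\partial^2$, see Theorem~\ref{thm:diff} and Corollary~\ref{cor:BM}. It is given by \eqref{eq:D}; we do not obtain it in closed form.

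The theorem reflects the following mechanism. Tunneling passes through a stripe of the plus phase bounded by two interfaces. An interface at a given height has weight
\begin{equation}\label{eq:zeta}
\zeta_K=\Big(\frac{\sinh\alpha}{2\pi K}\Big)^{1/2}e^{-\alpha K}.
\end{equation}
The two interfaces diffuse independently and annihilate when they meet. The resulting gap is $4(D/K)\zeta_K^2$, which is the first term in (i). Stripes in the other direction give the second term.

\subsection{Related results and discussion}
Nardi and Zocca \cite{NZ} studied tunneling for the Ising and Potts models on a fixed grid as $\beta\to\infty$. They found the energy barrier, which on the torus is $4K+4$ in our normalization, and deduced logarithmic asymptotics and the exponential law. In that regime Bet, Gallo and Nardi \cite{BGN} described the typical paths, and Kim and Seo \cite{KS1} computed the prefactor. Kim and Seo \cite{KS2} then let the square torus grow, and proved that the mean Metropolis transition time between the ground states is asymptotic to $\frac18e^{(4K+4)\beta}$ when $e^{2\beta}\gg K^3$. This is the closest earlier result. Under its hypothesis the Gibbs measure still concentrates on the ground states.

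At fixed temperature, Thomas \cite{Th} proved that the gap with free boundary conditions is exponentially small for large $\beta$. Martinelli \cite{Ma} and Cesi, Guadagni, Martinelli and Schonmann \cite{CGMS} identified its exponential rate with the surface tension. For a vanishing positive field, Schonmann and Shlosman \cite{SS} found the exponential rate of the relaxation time, and Gaudilli\`ere, Milanesi and Vares \cite{GMV} proved an exponential law in finite volume. Relaxation inside one phase is the subject of \cite{LMST,GS} and of the recent polynomial bound of Ganguly and Gheissari \cite{GG}. We know of no earlier result that determines even the power of $K$ in Theorem~\ref{thm:main}.

The picture of two diffusing interfaces was used, nonrigorously and with numerical input, by Brendel, Barkema and van Beijeren \cite{BBB}. The mobility goes back to Spohn's theory of interface motion \cite{Sp}. The main difficulty is to show that it exists and is positive at every $\beta>\beta_c$.

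Our proof rests on two observations. First, gradients of functions evolve under a symmetric, positivity preserving semigroup, a discrete analogue of the Helffer--Sj\"ostrand representation \cite{HS}. By a Perron--Frobenius argument, the gradient of a slowly varying function then has a universal profile near an interface. This replaces the analysis of closed forms in Varadhan's non-gradient method \cite{Va}. Second, there is an explicit local current that preserves $\mu$ and transports interfaces at nonzero speed. It fixes the amplitude of the profile. This current comes from K\"unsch's irreversible dynamics for the planar Ising measure \cite{Ku}, see also \cite{GB}. For the equilibrium estimates we use the random-line weights of Pfister and Velenik \cite{PV}, cluster swapping as in Sheffield \cite{Sh}, and a reflection in the spirit of Messager and Miracle-Sol\'e \cite{MMS}.

Both observations use that the spins take two values. We do not treat Potts models with $q\ge3$, nor open boundary conditions.

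\section{Geometry of Ising configurations and free energy landscape analysis}\label{sec2}

This section identifies the configurations through which tunneling takes place and computes their weight. In Sections~\ref{sec2}--\ref{sec4} we assume only that $K\to\infty$ with $(1-o(1))K\le L\le RK$. When $L/K\to1$, the results therefore also apply with the axes exchanged.

Draw the dual edge between any two neighbors with different spins. Where four such edges meet, pair north with west and south with east, and call these two turns \emph{permitted}. This rule splits any even subgraph of the dual lattice into closed paths, the \emph{contours}, which become disjoint simple loops when corners are rounded. The contours of a configuration are the boundaries of its clusters.

A contour is \emph{wrapping} if it is not contractible. The wrapping contours of a configuration are even in number and have the same homology class up to sign. There are none exactly on $\cX^+\cup\cX^-$. They cut the torus into regions. Each region has a sign, that of its spins which no contractible contour surrounds. Let $\sg(x)$ be the sign of the region of $x$, and let $\Gamma(\s)$ record the wrapping contours and the signs of the regions.

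A \emph{stripe} is a configuration with exactly two wrapping contours, of horizontal homology class and of total length at most $C_0(K+L)$. The constant $C_0$ is fixed after Lemma~\ref{lem:arc}. Let $\cS$ be the set of stripes and $\cS'$ the analogous set with vertical contours. The plus region of a stripe has a lower and an upper boundary. Let $a,b\in\R/\Z$ be the heights of their highest points divided by $L$, and let $w$ be the fraction of sites in the plus region.

Let $\mu^\pm$ be the pure phases on $\Z^2$ and $m^*=\mu^+(\s_0)$. A stripe is \emph{$\delta$-regular} if each wrapping contour lies within $\delta L$ consecutive rows, all other contours have length at most $\sqrt K$, and $|\sum_{x\in A}(\s_x-m^*\sg(x))|\le\delta KL$ for every band $A$ of consecutive rows. Put
\[
p=\tfrac12L^2\zeta_K^2,\qquad T=KL^2.
\]
A set is \emph{negligible} if its $\mu$-probability is $O(K^{-n}p)$ for every $n$. The configurations within a bounded number of flips of a negligible set form a negligible set.

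\begin{thm}[Structure of the free energy landscape]\label{thm:land}
\leavevmode
\begin{itemize}
\item[\rm(i)] Outside a negligible set, every configuration lies in $\cX^+\cup\cX^-\cup\cS\cup\cS'$, and no single flip joins $\cX^-$ to $\cX^+$. If $\liminf L/K>1$, then $\cS'$ is negligible.
\item[\rm(ii)] We have $\mu(\cS)\le K^Cp$ for some constant $C$. If $\Phi$ is continuous on $(\R/\Z)^2$ and vanishes near the diagonal, then $\mu(\Phi(a,b);\cS)=p\int\Phi+o(p)$.
\item[\rm(iii)] For every $\delta>0$, the stripes that are not $\delta$-regular form a negligible set.
\end{itemize}
\end{thm}

Subsection~\ref{sub21} collects notation and known facts. Subsection~\ref{sub22} bounds the weights of long contours, and Subsection~\ref{sub23} describes the configuration away from them. The theorem is proved in Subsection~\ref{sub24} and used in Subsection~\ref{sub25} to build test functions.

\subsection{Definitions and notation}\label{sub21}
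Positive constants $c,C$ may depend on all fixed data, but not on $K$ or $L$. The box of radius $r$ around $x$ is $B_r(x)$, and $B_r=B_r(0)$. For a local function $G$ we put $G_x(\s)=G(\s_{x+\cdot})$. The configuration $\s^{x,\pm}$ is $\s$ with the spin at $x$ set to $\pm1$, and
\[
\nabla_xf(\s)=f(\s^{x,+})-f(\s^{x,-}),\qquad c_x^\pm(\s)=c_x(\s^{x,\mp}).
\]
We write $\mu^\Gamma$ for $\mu$ conditioned on $\Gamma$. Let $d(x)$ be the least integer $r\ge1$ such that a wrapping contour meets $x+[-r,r]^2$, truncated at $K$. On $\cS$,
\begin{equation}\label{eq:count}
\#\{x:d(x)\le r\}\le Cr^2K.
\end{equation}

All copies of the dynamics are driven by the same two independent Poisson processes of marks $(x,t,u)$, with $u\in[0,\max c_x]$. An up mark sets the spin at $x$ to $+1$ if $u\le c_x^+$, and a down mark sets it to $-1$ if $u\le c_x^-$. Since $c^+_x$ is increasing and $c_x^-$ is decreasing, $X_t^\s$ increases with $\s$ and with the set of up marks, and decreases with the set of down marks. We also use \emph{finite speed of propagation}: except with probability $(Ct/r)^r$, the spin at $x$ at time $t$ is determined by the initial spins and the marks in $B_r(x)$.

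Let $\tanh\beta^*=e^{-2\beta}$, so that $\beta^*<\beta_c$. For a set $E$ of dual edges, let $\langle\cdot\rangle_E$ be the free Ising measure on $E$ at inverse temperature $\beta^*$, with spins $s_u$. Besides the Griffiths and Harris--FKG inequalities, we use four known facts.
\begin{itemize}
\item[(F1)] There is a strictly convex norm $\alpha(\cdot)$ on $\R^2$, with the lattice symmetries and $\alpha(e_1)=\alpha$, such that $\langle s_us_{u+z}\rangle_E\le e^{-\alpha(z)}$ for all subgraphs $E$ of the square lattice; see \cite{PV}. In particular $\alpha(z)\ge\alpha\|z\|_\infty$, and $\alpha(z)>\alpha z_1$ unless $z\in[0,\infty)e_1$.
\item[(F2)] If $E$ and $E'$ agree within distance $r\le K/5$ of an edge $uv$, then $|\langle s_us_v\rangle_E-\langle s_us_v\rangle_{E'}|\le Ce^{-cr}$. This is the usual consequence of exponential decay in the subcritical wired random-cluster model with $q=2$; see \cite{Gr}.
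\item[(F3)] The spectral gap in $B_r$ with plus boundary conditions is at least $e^{-o(r)}$ \cite{CGMS,LMST}. By comparison of Dirichlet forms this holds for every $\varphi$.
\item[(F4)] Define $\varepsilon(\theta)\ge\alpha$ by $\cosh\varepsilon(\theta)=\cosh\alpha+1-\cos\theta$. Up to a common factor, the eigenvalues of the row-to-row transfer matrix are $\exp(\frac12\sum_\theta\pm\varepsilon(\theta))$, with an even number of minus signs. Here $\theta\in[0,2\pi)$ runs over the odd multiples of $\pi/K$ for eigenvectors that are even under the global spin flip, and over the even multiples for those that are odd \cite{Ka}.
\end{itemize}

\subsection{Contour weights}\label{sub22}
Let $Z(E)=\sum_\eta e^{-2\beta|\eta|}$, the sum running over even subgraphs $\eta\subseteq E$, and let $\mathbf P_E$ be the corresponding probability measure. We drop the index when $E$ is the whole dual torus. An \emph{arc} is a path that can occur as part of a contour. For an arc or a contour $\g$, let $[\g]$ consist of its edges and of the two remaining edges at each interior vertex where $\g$ does not make a permitted turn. Following \cite{PV}, put
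\[
q_E(\g)=\one_{\g\subseteq E}\,e^{-2\beta|\g|}\,\frac{Z(E\setminus[\g])}{Z(E)}.
\]
The $\mathbf P_E$-probability that given compatible contours $\g^1,\g^2,\dots$ occur is $q_E(\g^1)q_{E\setminus[\g^1]}(\g^2)\cdots$. If $\g$ is cut into arcs $\g'$ and $\g''$, then
\begin{equation}\label{eq:chain}
q_E(\g)\le q_E(\g')\,q_{E\setminus[\g']}(\g'').
\end{equation}
For an edge $e=uv\in E$, the high-temperature expansion gives
\begin{equation}\label{eq:edge}
Z(E)/Z(E\setminus e)=1+e^{-2\beta}\langle s_us_v\rangle_{E\setminus e}.
\end{equation}
Displacements along paths are always measured in the universal cover.

\begin{lem}[Weight of arcs]\label{lem:arc}
There is $c_0>0$ such that, for all $E$ and $u$, the arcs with $n$ steps starting from $u$ have total $q_E$-weight at most $Ce^{-c_0n}$. If $n\le K/5$, those with displacement $z$ have total weight at most $Ce^{-\alpha(z)}$.
\end{lem}
\begin{proof}
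We start with the second claim. By \eqref{eq:edge} and Griffiths' inequality, the weights increase when $E$ is replaced by its part in the planar box $B_{n+1}(u)$. Given an arc $\g$ and an even subgraph $\eta\subseteq E\setminus[\g]$, the union $\g\cup\eta$ is a term of the high-temperature expansion of $\langle s_us_{u+z}\rangle_E$. The union determines $\g$ up to boundedly many choices, since the continuation of $\g$ is forced at every vertex other than its two endpoints. Now apply (F1).

An arc with $n$ steps reaches distance $c\sqrt n$ from $u$, because it does not repeat edges. Cutting it there shows that the total weight is at most $Cn^Ce^{-c\sqrt n}$ for $n\le K/5$. This is below $1/2$ for some fixed $n$, and iterating \eqref{eq:chain} gives the first claim.
\end{proof}

We fix $C_0=3\alpha/c_0$. By the lemma, wrapping contours have $\mathbf P_E$-probability at most $Ce^{-cK}$. The contours of $\mu$ have law $\mathbf P$ conditioned on trivial homology modulo~$2$, and this condition has probability $1-o(1)$.

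For a contour with successive vertices $\g_i$, define
\[
N_n(z)=\max\{\alpha(z),c_0n\},\qquad
\mathrm{cost}_n(\g)=\frac1n\sum_{i=1}^{|\g|}N_n(\g_{i+n}-\g_i).
\]
The cost is at least $c_0|\g|$. If $\g$ is divided into $k$ arcs with displacements $z_1,\dots,z_k$, the triangle inequality gives
\begin{equation}\label{eq:tri}
\mathrm{cost}_n(\g)\ge\alpha(z_1)+\dots+\alpha(z_k)-Ckn.
\end{equation}

\begin{lem}[Costly contours]\label{lem:cost}
For every $\e\in(0,1)$, every sufficiently large fixed $n$ and every $s>0$, the $\mathbf P$-probability that some family of at most four contours has total cost at least $sK$ is at most $C_nK^8e^{-(1-\e)sK}$.
\end{lem}
\begin{proof}
Cut each contour into arcs of $n$ steps and a shorter remainder. By averaging, the starting point can be chosen so that the values of $N_n$ on these arcs add up to at least the cost minus $Cn$. By Lemma~\ref{lem:arc}, the sum of $q_E(\g)e^{(1-\e)N_n(z)}$ over arcs $\g$ of $n$ steps from a given point, with $z$ the displacement of $\g$, is at most $Cn^2e^{-\e c_0n}\le\frac12$. Use \eqref{eq:chain} and Markov's inequality, and sum over the starting points and the numbers of arcs.
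\end{proof}

\subsection{Local properties away from the interfaces}\label{sub23}

\begin{lem}[Bulk estimates]\label{lem:bulk}
The following hold for every $n$, uniformly over the values of $\Gamma$ on $\cX^+\cup\cX^-\cup\cS$.
\begin{itemize}
\item[\rm(a)] The $\mu^\Gamma$-probability that a given point lies on or inside a contractible contour of length at least $n$ is at most $Ce^{-cn}$.
\item[\rm(b)] Let $r\le d(x)/10$. Under $\mu^\Gamma$, the conditional law of the spins in $B_r(x)$ given those outside $B_{2r}(x)$ is at expected total variation distance at most $Ce^{-cr}$ from the marginal of $\mu^{\sg(x)}$.
\item[\rm(c)] If $\s\sim\mu^\Gamma$ and $1\le t\le\sqrt{d(x)}$, then $\PP\big(X_t^\s(x)\ne X_t^{\sg(x)}(x)\big)\le C_nt^{-n}$.
\item[\rm(d)] For a local function $G$, a set $A\subseteq\Lambda$ and $\delta>0$, we have $|\sum_{x\in A}(G_x-\mu^{\sg(x)}(G))|\le\delta KL$ except with $\mu^\Gamma$-probability $O(K^{-n})$.
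\end{itemize}
\end{lem}
\begin{proof}
(a) Given $\Gamma$, the other contours have law $\mathbf P_E$, for a suitable $E$, conditioned on having no wrapping contour. Apply Lemma~\ref{lem:arc}. The same lemma in the plane gives the same bound for $\mu^\pm$.

(b) Suppose that $\sg(x)=+$ and that $r$ is large. Except with probability $Ce^{-cr}$, no contour crosses $B_{4r}(x)\setminus B_{2r+2}(x)$. On this event no change inside $B_{2r}(x)$ affects $\Gamma$, so the conditional law is the Gibbs law in that box. Couple it monotonically with the law with plus boundary conditions, exploring first the nearest-neighbor minus paths from the boundary. The two samples agree on $B_r(x)$ unless such a path reaches $B_r(x)$. A minus path in a plus region lies inside a contractible contour, so by (a) this has averaged probability at most $Ce^{-cr}$. The same comparison applies to $\mu^+$.

(c) Let $\sg(x)=+$. By (b), finite speed of propagation and the stationarity of $\mu^+$, we have $\E X_t^\s(x)\ge m^*-Ce^{-cd(x)}$. Dominate $X^+$ by the dynamics in $B_\ell(x)$ with plus boundary conditions, where $\ell=\lceil M\log t\rceil$ and $M$ is a large constant. By (F3),
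\[
\E X_t^+(x)\le m^*+Ce^{-c\ell}+\exp(C\ell^2-t^{1-o(1)}).
\]
Since $X^\s\le X^+$, the claim follows. This reduction to a logarithmic box is the one used in \cite{LMST,GS}.

(d) Let $r=K^{1/4}$. By \eqref{eq:count} we may discard the sites with $d(x)<10r$. Expand the $2n$-th moment of the remaining sum. By (b), a term is $O(e^{-cr})$ unless each of its sites is within distance $3r$ of another. The moment is therefore at most $C_n(KLr^2)^n$, and Markov's inequality concludes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:land}}\label{sub24}
By Lemma~\ref{lem:cost}, for every $\e>0$ and all large fixed $n$, outside a negligible set
\begin{equation}\label{eq:cheap}
\text{every family of at most four contours has total cost less than }(2\alpha+\e)K.
\end{equation}

(i) Take $\e$ small. By \eqref{eq:tri} and (F1), condition \eqref{eq:cheap} excludes four wrapping contours, two contours of a class that is neither horizontal nor vertical, and two contours of total length above $C_0K$. If $\liminf L/K>1$, it also excludes two vertical contours.

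Suppose now that $\s\in\cX^-$ and $\s^x\in\cX^+$. Take a disc of bounded radius around $x$ outside which the contours of $\s$ and $\s^x$ agree. Cut the contours of $\s$ that meet it at their visits to it. Closed up inside the disc, each of the resulting arcs has a homology class, and these classes add up to zero. If they spanned a group of rank at most one, some non-contractible loop would avoid the disc and all contours. It would have sign $-$ in $\s$ and sign $+$ in $\s^x$, which is impossible. So the rank is two, and at least three classes are nonzero. By \eqref{eq:tri} this contradicts \eqref{eq:cheap}.

(ii) Cut the two contours of a stripe into boundedly many arcs of at most $K/5$ steps. Lemma~\ref{lem:arc} and the triangle inequality give $\mu(\cS)\le K^Ce^{-2\alpha K}$, which is the first claim.

Let $\Sigma$ be the sum of $q(\g)$ over horizontal wrapping contours. Let $Z^{\rm a}/Z^{\rm p}$ be the ratio of the partition functions with antiperiodic and with periodic conditions in the vertical direction. It equals the ratio of the $\mathbf P$-probabilities of the horizontal and the trivial homology class modulo~$2$. Given one wrapping contour, the probability of a further one is $O(e^{-cK})$. A single contour that is horizontal only modulo~$2$ has cost at least $(2\alpha-o(1))K$. Hence
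\[
Z^{\rm a}/Z^{\rm p}=(1+o(1))\Sigma+O(e^{-3\alpha K/2}).
\]
On the other hand, $Z^{\rm p}$ and $Z^{\rm a}$ are the sum and the difference of the traces of the $L$-th power of the transfer matrix on the even and odd subspaces. By (F4),
\[
Z^{\rm a}/Z^{\rm p}=\tanh(L\Delta_K/2)+O(K^2e^{-2\alpha L}),\qquad
\Delta_K=\frac12\sum_{k=0}^{2K-1}(-1)^{k+1}\varepsilon\Big(\frac{\pi k}K\Big)=-K\sum_{l\text{ odd}}\hat\varepsilon_{lK},
\]
where $\hat\varepsilon_l$, $l\in\Z$, are the Fourier coefficients of $\varepsilon$. As a function of $z=e^{i\theta}$, $\varepsilon$ is analytic off $[0,e^{-\alpha}]\cup[e^\alpha,\infty)$, and it behaves like $(2\sinh\alpha)^{1/2}(1-ze^{-\alpha})^{1/2}$ near $e^\alpha$. Integrating along the cut gives
\[
\hat\varepsilon_K\sim-\frac{(2\sinh\alpha)^{1/2}}{2\sqrt\pi}K^{-3/2}e^{-\alpha K}.
\]
Thus $\Delta_K\sim2\zeta_K$ and $\Sigma\sim L\zeta_K$.

If a horizontal contour does not lie within $\delta L$ rows, divide it at its lowest and highest points. By \eqref{eq:tri} and strict convexity, its cost is at least $(\alpha+c_\delta)K$ with $c_\delta>0$. Such contours, and those longer than $C_0K/2$, therefore contribute $o(\Sigma)$ to $\Sigma$, and stripes containing one are negligible. For two of the remaining contours at mutual distance of order $K$, \eqref{eq:edge} and (F2) give $q_{E\setminus[\g]}(\g')\sim q(\g')$, with $E$ the dual torus. So a stripe has lower boundary $\g$ and upper boundary $\g'$ with probability $(\frac12+o(1))q(\g)q(\g')$, where $\frac12$ accounts for the signs. Summing and using translation invariance proves (ii).

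(iii) We have just treated the vertical extent of the wrapping contours. The other two conditions follow from Lemma~\ref{lem:bulk}(a),(d) and $\mu(\cS)\le K^Cp$. \qed

\subsection{Test functions}\label{sub25}
A \emph{chart} is a pair of open arcs $I,J\subset\R/\Z$ with disjoint closures. We write $x\in I$ if $x_2/L\in I$. Let $\cS(I,J)$ be the set of stripes whose lower boundary lies in the rows $I$ and whose upper boundary lies in the rows $J$. It has probability $O(p)$. On it we estimate $a$ and $b$ by
\[
\hat a=\mathrm{mid}(I)-\frac1{2m^*KL}\sum_{x\in I}\s_x,\qquad
\hat b=\mathrm{mid}(J)+\frac1{2m^*KL}\sum_{x\in J}\s_x .
\]
For $\Phi\in C_c^\infty(I\times J)$ put $[\Phi]=\Phi(\hat a,\hat b)\one_{\cS(I,J)}$.

Similarly, let $\hat w=\frac12+(2m^*KL)^{-1}\sum_x\s_x$. For a smooth $\Theta:\R\to\R$ with $\Theta'$ compactly supported in $(0,1)$, let $\phi_\Theta$ equal $\Theta(0)$ on $\cX^-$, $\Theta(1)$ on $\cX^+$, $\Theta(\hat w)$ on $\cS\cup\cS'$, and $0$ elsewhere. On $\delta$-regular stripes all three estimates have error $O(\delta)$.

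\begin{lem}[Gradients of test functions]\label{lem:test}
Outside a negligible set, for all $x$,
\begin{align}
\nabla_x[\Phi]&=\frac{\one_{x\in J}[\partial_b\Phi]-\one_{x\in I}[\partial_a\Phi]}{m^*KL}+O(K^{-4})\one_{\cS(I,J)},\label{eq:gradPhi}\\
\nabla_x\phi_\Theta&=\Big(\frac{\Theta'(\hat w)}{m^*KL}+O(K^{-4})\Big)\one_{(\cS\cup\cS')\cap\{c\le w\le1-c\}}.\label{eq:gradTheta}
\end{align}
Moreover, outside a negligible set, $[\Phi]\ne0$ implies that the wrapping contours are at distance at least $cK$ from the ends of $I$ and $J$.
\end{lem}
\begin{proof}
The last claim follows from regularity with small $\delta$. In a $\delta$-regular stripe, a band of $\delta L$ rows that avoids the wrapping contours contains many disjoint horizontal cycles with the sign of its region. One of them survives any flip.

If $[\Phi](\s)\neq0$, apply this at both ends of $I$ and of $J$. With Theorem~\ref{thm:land}(i), it shows that all neighbors of $\s$ lie in $\cS(I,J)$. Taylor's formula then gives \eqref{eq:gradPhi}.

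In the same way, a regular stripe with $c\le w\le1-c$ remains in $\cS$ after a flip. One with $w<c$ remains in $\cS\cup\cX^-$, and $\phi_\Theta$ keeps the value $\Theta(0)$ if $c$ is small. The case $w>1-c$ is symmetric. Together with Theorem~\ref{thm:land}(i) this gives \eqref{eq:gradTheta}.
\end{proof}

By the lemma and Theorem~\ref{thm:land}(ii),
\begin{equation}\label{eq:testfacts}
\mu([\Phi])=p\int\Phi+o(p),\qquad \sum_x\mu|\nabla_x[\Phi]|\le Cp,\qquad
\mu\big((P_t[\Phi]-[\Phi])^2\big)\le t\,\cE([\Phi])\le\frac{Ctp}{K^2}.
\end{equation}

\section{The configuration seen from an interface}\label{sec3}

We now describe a stripe near a typical point of its upper boundary. Let $\Omega=\{\pm1\}^{\Z^2}$, and let $U_r\subset\Omega$ be the closed set on which an infinite contour meets $[-r,r]^2$. This set does not depend on the spins in $B_{r-2}$. An \emph{interface measure} is a measure $\Pi$ on $\Omega$ with the following properties.
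\begin{itemize}
\item[(P1)] $\Pi$ is translation invariant and $\Pi(U_r)\le Cr^2$.
\item[(P2)] $\Pi(G(\s^x))=\Pi\big(G(\s)\exp(-2\beta\s_x\sum_{y\sim x}\s_y)\big)$ for all $x$ and all measurable $G\ge0$.
\item[(P3)] Almost every configuration has exactly one infinite contour. When it is oriented with the plus spins on its right, $\g_n/n$ tends to a positive multiple of $e_1$ as $n\to\pm\infty$.
\item[(P4)] The part of $U_r$ on which a finite contour of length at least $n$ meets $B_r$ has measure at most $Cr^4e^{-cn}$.
\end{itemize}
Such a measure is $\sigma$-finite. Its total mass is infinite unless it vanishes, since the interface can be at any height.

\begin{prop}[Local limit]\label{prop:local}
Up to a constant factor there is exactly one nonzero interface measure $\Pi$. Every event invariant under flips and translations is null or has null complement. Moreover, $\Pi$ can be normalized so that the following holds. Let $W=W_K\ge0$ be uniformly bounded and supported on $\cS(I,J)$, with $\sum_x\mu|\nabla_xW|=o(Kp)$. Then for every local $G$ and every $r$,
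\begin{equation}\label{eq:local}
\frac1K\,\mu\Big(W\sum_{x:\,d_b(x)\le r}G_x\Big)=\Pi(G;U_r)\,\mu(W)+o(p),
\end{equation}
where $d_b$ is defined like $d$, using only the upper boundary.
\end{prop}

\subsection{Uniqueness}\label{sub31}
Let $\Pi,\Pi'$ be nonzero interface measures, and consider $(\s,\s')$ under $\Pi\otimes\Pi'$. Let $h_i^-\le h_i^+$ be the lowest and highest points at which the infinite contour of $\s$ crosses column $i$, and define $h'^\pm_i$ likewise. We claim that almost everywhere
\begin{equation}\label{eq:osc}
\limsup_{i\to\pm\infty}\,(h_i^--h_i'^+)=+\infty,\qquad\limsup_{i\to\pm\infty}h_i^-=+\infty .
\end{equation}
Modulo vertical translations, each measure is finite and invariant under the horizontal shift. So $Y_i=h_i^--h_i'^+$ has stationary increments, and $Y_i/i\to0$ by (P3). Sums of a stationary sequence that tend to infinity do so at least linearly \cite{Ke}. Hence $\bar Y=\limsup_{i\to\infty}Y_i>-\infty$.

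On the event $\bar Y<\infty$ the sequence $Y_i-\bar Y$ is stationary, so Poincar\'e recurrence gives $Y_0\le\bar Y$. But setting all spins of $\s$ in a large box to $+1$ makes $Y_0$ as large as we like without changing $\bar Y$. By (P2), the event $\bar Y<\infty$ is therefore null. The other statements in \eqref{eq:osc} have the same proof.

Now open each edge $xy$ with $\s_x=\s_y\ne\s'_x=\s'_y$ independently with probability $1-e^{-4\beta}$. On the set where $\s\ne\s'$, the joint weight is that of an Ising model at inverse temperature $2\beta$, and these edges are its Edwards--Sokal bonds. By (P2), exchanging $\s$ and $\s'$ on the finite bond clusters that meet a given box preserves the measure.

All bond clusters are finite. Indeed, a bond cluster lies inside a finite contour of $\s$ or $\s'$, or else it lies on the plus side of one infinite contour and on the minus side of the other. In the second case it has finitely many sites in each column. It is also blocked on the left and on the right, by \eqref{eq:osc} and its counterpart with $\s,\s'$ exchanged.

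Let $A,A'$ be local events. Start from $(A\cap U_r)\times(A'\cap U_r)$ and exchange the configurations on all bond clusters meeting $B_n$. This exchanges them on all of $B_n$. By (P4) and Borel--Cantelli, finite contours meeting $B_k$ have length at most $\sqrt k$ for all large $k$. For large $n$, the modified sites thus lie in $B_{2n}\cup\{|x_2|\le|x_1|/2\}$. Each configuration has an infinite minus path going up from near $(0,3n)$ and an infinite plus path going down from near $(0,-3n)$, both avoiding this set. So both new configurations lie in $U_{4n}$, except on a set whose measure vanishes as $n\to\infty$.Each new configuration also has a contour running from $[-r,r]^2$ to the boundary of $B_n$. By (P1) and (P4), these two contours are infinite except on a set of measure $Cn^6e^{-cn}$. Letting $n\to\infty$ gives
\[
\Pi(A\cap U_r)\,\Pi'(A'\cap U_r)\le\Pi(A'\cap U_r)\,\Pi'(A\cap U_r).
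\]
By symmetry this is an equality, so $\Pi$ and $\Pi'$ are proportional. The restriction of $\Pi$ to an invariant event is again an interface measure, which proves the second claim of Proposition~\ref{prop:local}.

\subsection{Existence and convergence}
The left side of \eqref{eq:local} defines a measure on $\Omega$ of mass at most $Cr^2p$. Divide it by $p$, and pass to a subsequence along which it converges weakly to some $\Pi_r$ for every $r$, and $\mu(W)/p\to M$. The measures $\Pi_r$ increase with $r$. Let $\Pi$ be their limit.

By Lemma~\ref{lem:bulk}(a), apart from mass $Cr^4e^{-cn}$, the only contour of length at least $n$ meeting $B_r(x)$ is the upper boundary. It follows that $\Pi_r$ is the restriction of $\Pi$ to $U_r$, that (P4) holds, and that local functions of the upper boundary converge to the same functions of the infinite contours. A unit translate of $\Pi_r$ lies between $\Pi_{r-1}$ and $\Pi_{r+1}$, which gives (P1). For (P2), change variables by a flip in $B_{r-2}(x)$. This does not affect the condition $d_b(x)\le r$, and the change in $W$ contributes $o(p)$ by hypothesis.

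To prove (P3), let $\hat\Pi$ be the measure on sequences of steps obtained from $\Pi$ by starting at each visit of an infinite contour to a fixed dual vertex. It is the limit of the measures obtained by summing over all starting points on the upper boundary, with weight $W/(Kp)$. So $\hat\Pi$ is finite and stationary, and the integral of one step is $Me_1$. By the ergodic theorem, $\g_n/n$ has a limit $V$ as $n\to\pm\infty$, and $\hat\Pi(V)=Me_1$.

The lower boundary has cost at least $\alpha K$. By \eqref{eq:cheap}, the upper one has cost at most $(\alpha+\e)K$. Letting $K\to\infty$, then $n\to\infty$, then $\e\to0$, we obtain
\[
\hat\Pi\big(\max\{\alpha(V),c_0\}\big)\le\alpha M=\hat\Pi(\alpha V_1).
\]
By (F1), $V$ is almost everywhere a positive multiple of $e_1$. Thus every infinite contour has the plus spins below it and the minus spins above it. Two consecutive ones would give opposite signs to the region between them, so there is only one.

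Hence $\Pi$ is an interface measure. By uniqueness it is determined by $\hat\Pi(V)=Me_1$. Taking $W=[\Phi]$ with $\Phi\ge0$ nonzero shows that $M>0$ occurs. Normalizing by $M=1$ completes the proof of Proposition~\ref{prop:local}. \qed

\section{Motion of the interfaces}\label{sec4}

Call a sequence of functions $f$ on $\cX$ \emph{slow} if $f=P_Kg$, where $\|g\|_\infty=O(1)$ and $\cE(g)=O(p/T)$. The next theorem says that, tested against slow functions, $T\cL$ acts as $D$ times the Laplacian in $(a,b)$.

\begin{thm}[Existence of the mobility]\label{thm:diff}
There is $D\in(0,\infty)$, depending only on $\beta$ and $\varphi$, such that for every slow $f$, every chart and every $\Phi\in C_c^\infty(I\times J)$,
\begin{equation}\label{eq:first}
\begin{aligned}
\frac L{m^*}\sum_{x\in J}\mu(\kappa_x\nabla_xf\,[\Phi])&=-D\,\mu(f[\partial_b\Phi])+o(p),\\
\frac L{m^*}\sum_{x\in I}\mu(\kappa_x\nabla_xf\,[\Phi])&=D\,\mu(f[\partial_a\Phi])+o(p),
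\end{aligned}
\end{equation}
where $\kappa_x=c_x^+c_x^-/(c_x^++c_x^-)$. Moreover,
\begin{equation}\label{eq:second}
T\cE(f,[\Phi])=-D\,\mu(f[\Delta\Phi])+o(p).
\end{equation}
\end{thm}

In Subsection~\ref{sub41} we show that the gradient of a slow function concentrates near the interfaces, and in Subsection~\ref{sub42} that its profile there is unique up to a factor. The current of Subsection~\ref{sub43} determines this factor in Subsection~\ref{sub44}.

\subsection{Evolution of gradients}\label{sub41}
A \emph{form} is a family $u=(u_x(\s))$ in which $u_x$ does not depend on $\s_x$. Equivalently, it is a function on the edges $\{\s,\s^x\}$ of the hypercube $\cX$, oriented upward. Give such an edge the conductance $\mu(\s)c_x(\s)$. The associated inner product is
\[
\langle u,u'\rangle=\sum_x\mu(\kappa_xu_xu'_x),\qquad\text{so that}\qquad\cE(f,g)=\langle\nabla f,\nabla g\rangle .
\]

\begin{lem}[Gradient semigroup]\label{lem:hodge}
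There is a self-adjoint operator $\cA\le0$ on forms with $\cA\nabla=\nabla\cL$ and
\begin{equation}\label{eq:A}
(\cA u)_x(\s)=\sum_{y\ne x}r_{xy}(\s)\big(u_x(\s^y)-u_x(\s)\big)+\sum_{y\sim x}\sum_\pm r^\pm_{xy}(\s)\,u_y(\s^{x,\pm})-(c_x^++c_x^-)(\s)\,u_x(\s).
\end{equation}
The coefficients are local, translation covariant, and independent of $K$ and $L$. We have $r_{xy}>0$, with $r_{xy}=c_y$ unless $y\sim x$. For $y\sim x$, the functions $r^\pm_{xy}$ are nonnegative and not both identically zero.
\end{lem}
\begin{proof}
Consider a two-dimensional face of the hypercube, on which the spins at $x$ and $y$ vary. At each of its four corners put $k(\s)=\mu(\s)c_x(\s)c_y(\s)$. Detailed balance and the monotonicity of $c^\pm$ give
\[
k_\square:=\max\{k_{++},k_{--}\}\le\min\{k_{+-},k_{-+}\}.
\]
Let $\mathrm{curl}_\square u$ be the oriented sum of $u$ around the face, and define $\cA$ by
\[
-\langle u,\cA u\rangle=\mu\Big(\Big(\sum_x\s_xc_xu_x\Big)^2\Big)+\sum_\square k_\square(\mathrm{curl}_\square u)^2 .
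\]
Gradients have no curl, and $\cL f=-\sum_x\s_xc_x\nabla_xf$. Hence $\cA\nabla=\nabla\cL$.

In this quadratic form, two opposite edges of a face have matrix entry $-k_\square$. Two edges meeting at the corner $\s$ have entry $\s_x\s_y(k(\s)-k_\square)\le0$. Dividing by the conductances gives \eqref{eq:A}. If $x\not\sim y$, the four values of $k$ agree. If $x\sim y$ they do not, because $k_{+-}k_{-+}=e^{4\beta}k_{++}k_{--}$.
\end{proof}

So $Q_t=e^{t\cA}$ is a self-adjoint, positivity preserving contraction, and $Q_t\nabla=\nabla P_t$. Applying this to $\frac12\sum_y\s_y$, whose gradient is the constant form $1$, we get
\begin{equation}\label{eq:disc}
(Q_t1)_x(\s)=\E\,\#\{y:X_t^\s(y)\ne X_t^{\s^x}(y)\}.
\end{equation}

\begin{lem}[Localization]\label{lem:loc}
Let $\cS_0\subseteq\cS$ be determined by $\Gamma$, with $\mu(\cS_0)=O(p)$. For $r\ge1$, let $\chi^r_x(\s)$ be the indicator that $\s$ or $\s^x$ lies in $\cS_0\cap\{d(x)\ge r\}$. Then $\|Q_K\chi^r\|\le Cr^{-1}\sqrt{Kp}$.
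\end{lem}
\begin{proof}
Let $\chi$ be the analogous indicator for $\ell\le d(x)<2\ell$, and let $t=\ell^{1/4}$. Then
\[
\|Q_K\chi\|^2\le\|Q_{t/2}\chi\|^2\le\langle\chi,Q_t1\rangle\le C\sum_x\mu\big((Q_t1)_x;\ \cS_0,\ \ell\le d(x)<2\ell\big).
\]
Fix such an $x$ and let $\s\sim\mu^\Gamma$. Apart from an event of probability $Ce^{-c\ell}$, the flip at $x$ leaves $\Gamma$ unchanged, and the law of $\s^x$ is then at most $C\mu^\Gamma$. So Lemma~\ref{lem:bulk}(c) applies to both processes in \eqref{eq:disc} at all $y\in B_{\ell/2}(x)$. The other sites are handled by finite speed of propagation. Thus $\mu^\Gamma((Q_t1)_x)\le C\ell^{-4}$, and \eqref{eq:count} gives $\|Q_K\chi\|^2\le C\ell^{-2}Kp$. Sum the norms over $\ell=r,2r,4r,\dots$
\end{proof}

Call a form \emph{admissible} if it equals $Q_Ku'$ with $u'\ge0$ and $\|u'\|^2=O(p/T)$. The gradient of a slow function is the difference of two admissible forms. For admissible $u$, self-adjointness, Cauchy--Schwarz and Lemma~\ref{lem:loc} give
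\begin{equation}\label{eq:tail}
\sum_x\mu\big(u_x;\ \cS_0,\ d(x)\ge r\big)\le\frac{Cp}{rL}\qquad(r\ge1).
\end{equation}
If $Y$ is uniformly bounded and $\mu(Y^2;\cS_0)=o(p)$, then also
\begin{equation}\label{eq:repl}
\sum_x\mu(u_x|Y|;\cS_0)=o(p/L).
\end{equation}
To see this, use Cauchy--Schwarz and \eqref{eq:count} where $d(x)<r$, use \eqref{eq:tail} elsewhere, and let $r\to\infty$ last.

\subsection{The profile of a gradient near an interface}\label{sub42}
Let $\Omega_0=\{\pm1\}^{\Z^2\setminus\{0\}}$, and let $\nu$ be the image of $\kappa_0\Pi$ on $\Omega_0$. A local function $G$ on $\Omega_0$ defines a form $(G_x)$. Formula \eqref{eq:A} at $x=0$ then defines a local function $\cA G$ on $\Omega_0$. A \emph{profile} is a finite measure $\m=\omega\nu$, with $0\le\omega\in L^2(\nu)$, such that $\m(\cA G)=0$ for all local $G$.

\begin{lem}[Gradients converge to profiles]\label{lem:conv}
Let $u$ be admissible and $0\le\Phi\in C_c^\infty(I\times J)$. The measures
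\[
\m_K(G)=\frac Lp\sum_{x\in J}\mu(\kappa_xu_x[\Phi]G_x)
\]
on $\Omega_0$ have bounded mass, and every weak limit point is a profile.
\end{lem}
\begin{proof}
By \eqref{eq:tail}, the mass is bounded and the sites with $d(x)>r$ contribute at most $C/r$ to it. By Cauchy--Schwarz and \eqref{eq:local} with $W=[\Phi]$, the other sites contribute at most $C\nu(G^2)^{1/2}+o(1)$ to $\m_K(G)$, with $C$ independent of $r$. So every limit has a density in $L^2(\nu)$.

For local $G$, consider the form $\eta_x(\s)=\one_{x\in J}[\Phi](\s^{x,+})G_x(\s)$. The spectral theorem gives $\|\cA Q_K\|\le1/K$, so
\[
|\langle u,\cA\eta\rangle|\le\|\cA u\|\,\|\eta\|\le CK^{-1}\sqrt{p/T}\sqrt{KLp}=o(p/L).
\]
By \eqref{eq:A} and \eqref{eq:gradPhi}, outside a negligible set and for $x$ not next to an end of $J$,
\[
(\cA\eta)_x=\one_{x\in J}\big([\Phi](\cA G)_x+G_x\,\cL[\Phi]\big)+O(K^{-2})\one_{\cS(I,J)}.
\]
The negligible set contributes $o(p/L)$ to $\langle u,\cA\eta\rangle$, by Cauchy--Schwarz. By \eqref{eq:tail}, so do the error term and the sites next to the ends of $J$, where $\cA\eta$ is bounded and $d(x)\ge cK$.

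Finally, by \eqref{eq:gradPhi}, outside a negligible set $\cL[\Phi]$ is, up to $O(K^{-2})$, a combination with bounded coefficients of the averages of $\s_yc_y$ over $I$ and over $J$. Since $\mu^\pm(\s_0c_0)=0$, Lemma~\ref{lem:bulk}(d) shows that $\mu((\cL[\Phi])^2)=o(p)$. By \eqref{eq:repl}, this term also contributes $o(p/L)$. What remains is $\m_K(\cA G)\to0$.
\end{proof}

\begin{lem}[Uniqueness of the profile]\label{lem:PF}
Any two nonzero profiles are proportional.
\end{lem}
\begin{proof}
Write $\cA=\cA_0+\cA_1-C$, where $\cA_0$ is the first sum in \eqref{eq:A} and $\cA_1$ is a bounded nonnegative kernel. The operator $\cA_0$ generates a finite-range spin system $(\xi_t)$ on $\Omega_0$, with a Feller semigroup $S_t$ for which the local functions are a core \cite{Li}. So $\cA$ generates the semigroup
\begin{equation}\label{eq:dyson}
\bar Q_t=e^{-Ct}\Big(S_t+\int_0^tS_s\cA_1S_{t-s}\,ds+\cdots\Big)
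\end{equation}
with the same core, and every profile is invariant under $\bar Q_t$.

\emph{Step 1: $\bar Q_t$ is symmetric with respect to $\nu$.} The self-adjointness in Lemma~\ref{lem:hodge} amounts to local identities between the coefficients. By (P1) and (P2), these show that $\cA_1$ is symmetric for $\nu$ and that the rates of $\cA_0$ satisfy detailed balance. As $\nu$ is infinite, the symmetry of $S_t$ needs a short argument.

Let $\mathbb Q$ be the joint measure of $(\xi_0,\xi_t)$ with $\xi_0\sim\nu$. Let $\mathbb Q^n$ be its analogue with the spins outside $B_n$ frozen, which is symmetric. On $U_{\ell+1}\setminus U_\ell$, properties (P2) and (P4) and the coupling in Lemma~\ref{lem:bulk}(b) show that the spins in $B_{\ell/10}$ are distributed as under a combination of $\kappa_0\mu^+$ and $\kappa_0\mu^-$, up to mass $Ce^{-c\ell}$. These two measures are stationary for the frozen dynamics and have exponential tails for contours. By finite speed of propagation, $\mathbb Q^n((U_{\ell+1}\setminus U_\ell)\times U_r)\le C_{r,t}e^{-c\ell}$. Summing and using symmetry,
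\[
\sup_n\mathbb Q^n(U_r\times U_\ell^c)\le C_{r,t}e^{-c\ell}.
\]
On $U_\ell\times\Omega_0$, the measures $\mathbb Q^n$ converge weakly to $\mathbb Q$. A weak limit point of their restrictions to the compact set $U_\ell\times U_\ell$ is therefore symmetric and bounded by $\mathbb Q$, and it misses at most $C_{r,t}e^{-c\ell}$ of the $\mathbb Q$-mass of $U_r\times\Omega_0$. Letting $\ell\to\infty$ shows that $\mathbb Q$ is symmetric. So $S_t$ and $\bar Q_t$ are symmetric, and the density of a profile satisfies $\bar Q_t\omega=\omega$.

\emph{Step 2: a nonnegative solution of $\bar Q_t\omega=\omega$ is almost everywhere zero or almost everywhere positive.} Let $N=\{\omega=0\}$. By \eqref{eq:dyson}, $S_t\one_{N^c}=0$ on $N$. By symmetry, $S_t$ commutes with multiplication by $\one_N$, and $\one_N\nu$ is stationary. The rates are bounded below, so we may construct $\xi$ with an additional Poisson process of unconditional flips. Inserting one such flip at $y$ after the last mark near $y$ shows that the law of $(\xi_t)^y$ is absolutely continuous with respect to that of $\xi_t$. Hence $N$ is invariant under flips, up to null sets.

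The second term of \eqref{eq:dyson} now gives $\cA_1\one_{N^c}=0$ on $N$. For each $y\sim0$, one of $r_{0y}^\pm$ is positive on some local pattern, which can be produced by finitely many flips. So $N$ is also translation invariant, and Proposition~\ref{prop:local} applies.

\emph{Step 3.} Let $\omega,\omega'$ be the densities of two profiles of the same positive mass, and let $\psi=\min\{\omega,\omega'\}$. Then $\bar Q_t\psi\le\psi$, while $\nu(\omega\bar Q_t\psi)=\nu(\omega\psi)<\infty$. Since $\omega>0$, we get $\bar Q_t\psi=\psi$. The functions $\omega-\psi$ and $\omega'-\psi$ are nonnegative solutions with disjoint supports and equal integrals. By Step~2 both vanish.
\end{proof}

\subsection{A current that moves the interface}\label{sub43}
Let $\bar\s_x=\tanh(\beta\sum_{y\sim x}\s_y)$ be the conditional mean of $\s_x$ given the other spins, and define
\[
j_x=\tfrac12(\s_{x-e_2}-\s_{x+e_2})(1-\bar\s_x^2),\qquad
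\mathcal R_k=\sum_{x:\,x_2=k}\s_{x+e_2}\Big(\s_x-\frac{\tanh2\beta}2(\s_{x+e_1}+\s_{x-e_1})\Big).
\]

\begin{lem}[Conservation law]\label{lem:ward}
For every function $W$ on $\cX$ and every band of rows $k,\dots,l$,
\[
\sum_{x:\,k\le x_2\le l}\mu(j_x\nabla_xW)=\mu\big(W(\mathcal R_{k-1}-\mathcal R_l)\big).
\]
\end{lem}
\begin{proof}
Conditioning on the spins other than $\s_x$ gives
\[
\mu(j_x\nabla_xW)=\mu\big(W(\s_{x-e_2}-\s_{x+e_2})(\s_x-\bar\s_x)\big).
\]
When $\s_{x-e_2}\ne\s_{x+e_2}$, we have $\bar\s_x=\frac12\tanh(2\beta)(\s_{x+e_1}+\s_{x-e_1})$. Also, $\mathcal R_k$ is symmetric in the rows $k$ and $k+1$. So the sum of $(\s_{x-e_2}-\s_{x+e_2})(\s_x-\bar\s_x)$ over row $k$ is $\mathcal R_{k-1}-\mathcal R_k$, and the sum over rows telescopes.
\end{proof}

\begin{lem}[Averaging]\label{lem:avg}
Let $W=f[\Phi]$ with $f$ slow, and let $G$ be local with $\mu^+(G)=\mu^-(G)=0$.
\begin{itemize}
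\item[\rm(a)] If $x$ is at distance at least $cK$ from the rows $I\cup J$, then $\mu(WG_x)=O(K^{-n}p)$ for every $n$.
\item[\rm(b)] The limit $\bar G=\lim_{r\to\infty}\Pi(G;U_r)$ exists, and $K^{-1}\sum_{x\in J}\mu(WG_x)=\bar G\,\mu(W)+o(p)$.
\end{itemize}
\end{lem}
\begin{proof}
Fix $\Gamma$ and a site with $d(x)\ge K^{1/4}$, and let $\ell=K^{1/4}/20$. Sample $\s$ from $\mu^\Gamma$, and obtain $\s'$ by resampling $B_{2\ell}(x)$ under $\mu^\Gamma$. Except with probability $O(K^{-n})$, the processes $X^\s$ and $X^{\s'}$ agree at time $K^{1/10}$. This follows from Lemma~\ref{lem:bulk}(c) on $B_{4\ell}(x)$ and from finite speed of propagation elsewhere. Since $f=P_Kg$, we get $\E|f(\s)-f(\s')|=O(K^{-n})$.

The resampling changes $[\Phi]$ by $O(K^{-3/2})$, and not at all in case (a). With Lemma~\ref{lem:bulk}(b), this proves (a). It also shows that the sites with $d(x)\ge K^{1/4}$ contribute $O(K^{-1/2}p)$ in (b).

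Next, Lemma~\ref{lem:bulk}(b) gives $|\mu^\Gamma(G_xG_y)|\le Ce^{-c|x-y|}+Ce^{-cd(x)-cd(y)}$. By \eqref{eq:count}, the sum of $G_x$ over the sites of $J$ with $r<d(x)<K^{1/4}$ has conditional second moment at most $CK^{3/2}+CK^2e^{-cr}$. These sites therefore contribute at most $Ce^{-cr}p+o(p)$.

For the sites with $d(x)\le r$, write $W=(W+[\Psi])-[\Psi]$ with a test function $\Psi\ge\|f\|_\infty|\Phi|$. Both terms satisfy the hypothesis of Proposition~\ref{prop:local}, by \eqref{eq:testfacts} and \eqref{eq:tail}. So these sites contribute $\Pi(G;U_r)\mu(W)+o(p)$. The case $f=1$, $\int\Phi\neq0$ shows that $\Pi(G;U_r)$ is a Cauchy sequence, and (b) follows.
\end{proof}

By reflection symmetry $\mu^\pm(j_0)=0$, so $v=\lim_{r\to\infty}\Pi(j_0;U_r)$ exists.

\begin{lem}[Nonzero speed]\label{lem:v}
We have $v>0$.
\end{lem}
\begin{proof}
Let $\s'$ be the reflection of $\s$ in row $0$. On the half-plane $x_2\ge1$, open bonds for the pair $(\s,\s')$ as in Subsection~\ref{sub31}, and let $\mathcal C$ be the bond cluster of $e_2$. Let $G$ be either $j_0$ or $G'=\frac12(\s_{-e_2}-\s_{e_2})$.

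If $\mathcal C\subseteq B_{r-3}$, exchanging the spins of $\mathcal C$ with their mirror images preserves the measure, $U_r$ and $\bar\s_0$, and changes the sign of $G$. So this case contributes nothing to $\Pi(G;U_r)$. Otherwise $e_2$ and $-e_2$ lie in clusters of opposite signs and diameter at least $r-4$, so a contour of length at least $r-4$ passes between them. By (P4), apart from mass $Cr^4e^{-cr}$, this contour is infinite and $\s\in U_2$. By dominated convergence,
\[
\bar G=\Pi(G;\ \mathcal C\text{ is infinite}).
\]
Suppose that $\mathcal C$ is infinite and carries plus spins. Then it lies on the plus side of the infinite contour, and its mirror image lies on the minus side. So it has finitely many sites in each column, and $h_i^-<0$ in every column that it visits. This contradicts \eqref{eq:osc}. Hence $G'=1$ when $\mathcal C$ is infinite, and $v\ge(1-\tanh^24\beta)\,\bar G'$.

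Finally, $\sum_{x\in J}G'_x$ telescopes to half the difference between the magnetizations of two rows at the bottom of $J$ and two rows at its top. Lemma~\ref{lem:bulk}(b) and Lemma~\ref{lem:avg}(b) with $f=1$ then give $\bar G'=2m^*>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diff}}\label{sub44}
Choose an open arc $J'$ that contains the closure of $J$ and whose closure avoids that of $I$. Apply Lemma~\ref{lem:ward} to $W=f[\Phi]$ and the rows $J'$. The summands of $\mathcal R_k$ are even in $\s$, so they have the same mean in both phases. By Lemma~\ref{lem:avg}(a), the right side is $o(p/L)$. On the left side, use
\[
\nabla_xW=[\Phi]\nabla_xf+f\nabla_x[\Phi]-\s_x\nabla_xf\,\nabla_x[\Phi].
\]
By \eqref{eq:gradPhi} and \eqref{eq:tail}, the last term contributes $o(p/L)$, and so do the rows $J'\setminus J$. The middle term is evaluated by \eqref{eq:gradPhi} and Lemma~\ref{lem:avg}(b). We obtain
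\begin{equation}\label{eq:balance}
L\sum_{x\in J}\mu(j_x\nabla_xf\,[\Phi])=-\frac v{m^*}\,\mu(f[\partial_b\Phi])+o(p).
\end{equation}

Write $\nabla f$ as a difference of admissible forms and $\Phi$ as a difference of nonnegative test functions. By Lemma~\ref{lem:conv}, along subsequences the signed measure
\[
G\mapsto\frac Lp\sum_{x\in J}\mu(\kappa_x\nabla_xf\,[\Phi]G_x)
\]
converges to a linear combination $\m$ of profiles. The left side of \eqref{eq:balance}, divided by $p$, tends to $\m(j_0/\kappa_0)$.

This limit is not always zero. Indeed, for any test function $\Psi$, \eqref{eq:gradPhi} and Lemma~\ref{lem:loc} with $r=1$ give
\begin{equation}\label{eq:apriori}
\cE(P_K[\Psi])=\|Q_K\nabla[\Psi]\|^2\le C(KL)^{-2}Kp=Cp/T.
\end{equation}
So $P_t[\Psi]$ is slow, uniformly in $t\ge2K$. For $f=P_{2K}[\partial_b\Phi]$ with $\Phi\ne0$, \eqref{eq:testfacts} gives $\mu(f[\partial_b\Phi])\sim p\int(\partial_b\Phi)^2$. By \eqref{eq:balance} and Lemma~\ref{lem:v}, $\m(j_0/\kappa_0)\ne0$ in this case.

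Together with Lemma~\ref{lem:PF}, this shows that there is exactly one profile $\m^0$ of mass one, and that $\m^0(j_0/\kappa_0)\ne0$. Define
\begin{equation}\label{eq:D}
D=\frac v{(m^*)^2\,\m^0(j_0/\kappa_0)} .
\end{equation}
This nonzero number depends only on $\beta$ and $\varphi$. For general $f$ and $\Phi$ we have $\m=\m(1)\m^0$, so \eqref{eq:balance} is the first identity in \eqref{eq:first}. The second follows from the symmetry $x\mapsto-x$. Inserting \eqref{eq:gradPhi} into $\langle\nabla f,\nabla[\Phi]\rangle$ and using \eqref{eq:first} gives \eqref{eq:second}. Finally, for $f=P_{2K}[\Phi]$ the left side of \eqref{eq:second} is nonnegative, and the right side is asymptotic to $Dp\int|\nabla\Phi|^2$. So $D>0$. \qed

\begin{cor}[Brownian motion of the interfaces]\label{cor:BM}
Let $\Phi\in C_c^\infty(I\times J)$ be a probability density, and start the dynamics from the law proportional to $[\Phi]\mu$. Let $B$ be the Brownian motion with generator $D\Delta$ and initial density $\Phi$, killed on leaving $I\times J$. For $s>0$ and open $O\subseteq I\times J$,
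\[
\liminf\PP\big(X_{sT}\in\cS(I,J),\ (\hat a,\hat b)(X_{sT})\in O\big)\ge\PP(B_s\in O).
\]
\end{cor}
\begin{proof}
Define measures on $I\times J$ by $\rho_s(\Psi)=\mu([\Psi]P_{sT}[\Phi])/\mu([\Phi])$. By \eqref{eq:second} and \eqref{eq:apriori}, $\partial_s\rho_s(\Psi)=D\rho_s(\Delta\Psi)+o(1)$, uniformly for $sT\ge2K$. By \eqref{eq:testfacts}, $\rho_s(\Psi)=\int\Phi\Psi+o(1)$ for $sT\le2K$. Every limit point is thus a nonnegative solution of the heat equation in $I\times J$ with initial value $\Phi$. By the maximum principle it dominates the solution with zero boundary values.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

From now on $K\le L\le RK$. It suffices to argue along subsequences, so we may assume that $L/K$ converges and that $L-K$ is either constant or tends to infinity. Let $p'$ and $T'$ be $p$ and $T$ with the axes exchanged. Then $p/T=\zeta_K^2/(2K)$ and $p'/T'=\zeta_L^2/(2L)\le p/T$.

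Put $t_0=K^{1/4}$. Say that $\s$ \emph{has sign $\pm$ on} a set $A$ of sites if $X^\s_{t_0}=X^\pm_{t_0}$ on $A$ with probability at least $1-1/K$. Having sign $-$ on $A$ is a decreasing property of $\s$. Call $\s$ \emph{settled} if, for both signs, it has sign $\pm$ on $\{x:\sg(x)=\pm,\ d(x)\ge\sqrt K\}$. By Lemma~\ref{lem:bulk}(c), unsettled configurations have probability $o(1)$, and unsettled stripes form a negligible set.

\subsection{The spectral gap (Proof of Theorem~\ref{thm:main}(i))}
\emph{Step 1: an upper bound.} Take $\Theta$ with $\Theta(0)=-1$ and $\Theta(1)=1$. As in \eqref{eq:apriori}, formula \eqref{eq:gradTheta} and Lemma~\ref{lem:loc} give $\cE(P_L\phi_\Theta)\le Cp/T$. Since $L\cE(\phi_\Theta)\to0$, the variance of $P_L\phi_\Theta$ tends to $1$. Hence $\lambda\le Cp/T$.

\emph{Step 2: the eigenfunction.} There is an increasing eigenfunction $f$ for $\lambda$, as in \cite{Na}. Indeed, increasing functions span all functions, so some centered increasing $g$ has a nonzero projection $\lim_te^{\lambda t}P_tg$ on the eigenspace. Replacing $f(\s)$ by $f(\s)-f(-\s)$ and rescaling, we may take $f$ odd and equal to $\pm1$ at the constant configurations. Then $|f|\le1$, and $f$ is slow by Step~1. Also $f=P_tf+o(1)$ uniformly for $t=O(T)$. In particular,
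\begin{equation}\label{eq:pm}
f=\pm1+o(1)\quad\text{on the settled configurations of }\cX^\pm.
\end{equation}

Let $F_K(w)$ be the value of $f$ at a configuration that is plus on $\lfloor wL\rfloor$ consecutive rows and minus elsewhere. Extend it by $-1$ for $w<0$ and by $1$ for $w>1$. Along a subsequence, $F_K$ converges pointwise to a nondecreasing function $F$.

Suppose that $X^\s_{t_0}=X^-_{t_0}$ with high probability outside a band of relative height $w$. Let $\xi$ be plus on the concentric band of relative height $w+\delta$ and minus elsewhere. By finite speed of propagation, $X^\xi_{t_0}=X^+_{t_0}$ on the first band with high probability, so $X^\s_{t_0}\le X^\xi_{t_0}$. Therefore
\begin{equation}\label{eq:sand}
f(\s)\le F_K(w+\delta)+o(1).
\end{equation}
The same holds with the signs exchanged. For settled $\delta$-regular stripes we obtain
\begin{equation}\label{eq:sand2}
F_K(w-5\delta)-o(1)\le f\le F_K(w+5\delta)+o(1).
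\end{equation}

\emph{Step 3: thin stripes disappear.} We show that $F(0+)=-1$; by symmetry, $F(1-)=1$. The idea is to write a thin stripe as the overlap of two wide ones, which separate with positive probability.

Fix a small $\e>0$ and the chart $I=(-0.35,-0.3)$, $J=(-\e,\e)$. Sample $\s^1$ as in Corollary~\ref{cor:BM}, with $\Phi$ supported within distance $\delta$ of $(-\frac13,4\delta)$. Let $\s^2$ be the image of an independent copy under $x\mapsto-x$. Let $\xi$ be plus on the rows $[-\delta,\delta]$ and minus elsewhere. As in Step~2, with high probability $X_t^\xi\le\min\{X_t^{\s^1},X_t^{\s^2}\}$ at time $t_0$, and hence at all later times.

Let $A_1$ and $A_1'$ be the events that $X^{\s^1}_{sT}$ has sign $-$ on the rows $[0,\frac12]$ and on the rows $[2\e,\frac12]$, respectively. Define $A_2$ and $A_2'$ symmetrically for $\s^2$. The law of $X^{\s^1}_{sT}$ is at most $C\mu/p$, so it gives mass $o(1)$ to negligible sets. Outside such a set, $A_1'$ holds if $X^{\s^1}_{sT}\in\cS(I,J)$, and $A_1$ holds if moreover $\hat b<-\delta$. Choose $s$ small, and then $\delta$ much smaller than $\sqrt s$. By Corollary~\ref{cor:BM}, for large $K$,
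\[
\PP(A_i')\ge1-\e,\qquad\PP(A_i)\ge\tfrac13\qquad(i=1,2).
\]
Given the marks, $A_1$ and $A_2$ are independent. Their conditional probabilities decrease with the up marks and increase with the down marks. By the Harris inequality for Poisson processes, $\PP(A_1\cap A_2)\ge\frac19$.

When the three processes are ordered as above, $f(X^\xi_{sT})=-1+o(1)$ on $A_1\cap A_2$, and \eqref{eq:sand} gives $f(X_{sT}^\xi)\le F_K(5\e)+o(1)$ on $A_1'\cap A_2'$. Taking expectations,
\[
1+F(0+)\le\tfrac89\big(1+F(5\e)\big)+4\e .
\]
Letting $\e\to0$ proves that $F(0+)=-1$.

\emph{Step 4: the value of $\lambda$.} For any $\Theta$ as in Subsection~\ref{sub25}, we have
\begin{equation}\label{eq:eig}
\lambda\,\mu(f\phi_\Theta)=\sum_x\mu(\kappa_x\nabla_xf\,\nabla_x\phi_\Theta).
\end{equation}
View $b-a$ as an element of $[0,1)$, and write $\Theta'(b-a)$ as a finite sum of test functions $\Phi_i(a,b)$, each supported in a chart. By regularity, $\Theta'(\hat w)\one_\cS-\sum_i[\Phi_i]$ has second moment $o(p)$. Use \eqref{eq:gradTheta} and \eqref{eq:repl}, discard the rows outside each chart by \eqref{eq:tail}, and apply \eqref{eq:first}. Up to $o(p/T)$, the contribution of $\cS$ to the right side of \eqref{eq:eig} is
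\begin{equation}\label{eq:contrib}
\frac DT\sum_i\mu\big(f[\partial_a\Phi_i-\partial_b\Phi_i]\big)=-\frac{2Dp}T\Big(\int_0^1F\Theta''+o(1)\Big).
\end{equation}
The equality uses \eqref{eq:sand2} and Theorem~\ref{thm:land}(ii).

First let $\Theta$ have compact support in $(0,1)$, and replace $\phi_\Theta$ by $\phi_\Theta\one_\cS$. This removes $\cS'$ from \eqref{eq:gradTheta}. The left side of \eqref{eq:eig} is then $O(\lambda p)=o(p/T)$, so $\int F\Theta''=0$. Thus $F$ is affine on $(0,1)$, and Step~3 gives $F(w)=2w-1$.

Now let $\Theta(0)=-1$ and $\Theta(1)=1$. By \eqref{eq:pm}, $\mu(f\phi_\Theta)\to1$. Also $\int F\Theta''=-4$, so \eqref{eq:contrib} equals $(8D+o(1))p/T$. It remains to add the contribution of $\cS'$.
\begin{itemize}
\item If $L-K$ is constant, $f$ is also slow with the axes exchanged, and the contribution is $(8D+o(1))p'/T'$.
\item If $L-K\to\infty$ and $L/K\to1$, write $\nabla f=e^{\lambda L}Q_L\nabla f$. Lemma~\ref{lem:loc} and Cauchy--Schwarz bound the contribution by $C(\lambda p'/T')^{1/2}+o(p/T)=o(p/T)$.
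\item If $\lim L/K>1$, then $\cS'$ is negligible.
\end{itemize}
In all cases
\[
\lambda\sim8D\Big(\frac pT+\frac{p'}{T'}\Big)=4D\Big(\frac{\zeta_K^2}K+\frac{\zeta_L^2}L\Big).
\]
By \eqref{eq:zeta}, this is (i). \qed

\subsection{The tunneling time (Proof of Theorem~\ref{thm:main}(ii)--(iii))}
Let $X$ start from $\mu(\,\cdot\mid\cX^-)$, so that its law is at most $3\mu$ at all times. With high probability it coalesces with $X^-$ by time $t_0$. By Theorem~\ref{thm:land}, with high probability it stays in $\cX^-$ until then, and so does $X^-\le X$. For convergence in distribution we may therefore define $\tau$ using $X$.

The expected number of jumps of $X$ from a set $N$ before time $C/\lambda$ is $O(KL\mu(N)/\lambda)$. By (i), this tends to zero if $N$ is negligible. So, on $\{\tau\le C/\lambda\}$, the state just before $\tau$ is with high probability a settled $\delta$-regular stripe, horizontal or vertical. One upward flip takes it to $\cX^+$. By the proof of Lemma~\ref{lem:test}, this forces $w\ge1-O(\delta)$. The bound \eqref{eq:sand2} and Step~3 used only that $f$ is odd and increasing, with extreme values $\pm1$, and that $\lambda T\to0$. They therefore apply to both directions when $L/K\to1$. As $\delta$ is arbitrary,
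\begin{equation}\label{eq:commit}
\E\big(1-f(X_\tau);\ \tau\le C/\lambda\big)\to0.
\end{equation}

Fix $\eta>0$ and observe $X$ at the times $k\eta/\lambda$, $k=0,1,\dots$ At each such time it is, with high probability, a settled configuration of $\cX^+$ or $\cX^-$. Since $e^{\lambda t}f(X_t)$ is a martingale, \eqref{eq:pm} shows that the observed signs converge in law to a Markov chain that changes sign with probability $\frac12(1-e^{-\eta})$.

By \eqref{eq:commit} and the same martingale, the probability that $\lambda\tau\le k\eta$ but the first observation after $\tau$ is not in $\cX^+$ is at most $\eta/2+o(1)$. Hence, for fixed $k$,
\[
\Big|\PP(\lambda\tau>k\eta)-\Big(\frac{1+e^{-\eta}}2\Big)^k\Big|\le\frac\eta2+o(1).
\]
Taking $\eta=s/k$ and letting $k\to\infty$ gives $\PP(\lambda\tau>s)\to e^{-s/2}$.

The set $\cX^+$ is increasing. So, from every initial state, the process lies in $\cX^+$ at time $1/\lambda$ with probability at least $\PP(X^-_{1/\lambda}\in\cX^+)$, which tends to $\frac12(1-e^{-1})$. Thus $\lambda\tau$ has uniformly exponential tails, and $\lambda\E\tau\to2$. \qed

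\subsection{The mixing time (Proof of Theorem~\ref{thm:main}(iv))}
Fix $s>0$. By the previous subsection, $\PP(X^-_{s/\lambda}\in\cX^-)\to\frac12(1+e^{-s})$. The distance from equilibrium at time $s/\lambda$ is therefore at least $\frac12e^{-s}-o(1)$, which gives the lower bound.

At time $s/\lambda$, the ordered processes $X^-$ and $X^+$ are with high probability both settled and in $\cX^+\cup\cX^-$. They are in different phases with probability $e^{-s}+o(1)$. If they are in the same phase, they coalesce within a further time $t_0$ with high probability, and so do all copies between them. The distance from equilibrium at time $s/\lambda+t_0$ is thus at most $e^{-s}+o(1)$ from every initial state, which gives the upper bound. \qed

\end{document}
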